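\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathsf e}
\newcommand{\Id}{{\rm Id}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{\textbf{Stationary lorentzian varifolds as singular limits of
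nonlinear wave equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study solutions of $\Box u+\nabla W(u)/\eps^2=0$ in $\R^{1+n}$, with values
in $\R^k$, $k=1,2$, as $\eps\to0^+$, assuming only that the rescaled energy is
bounded. For $k=2$ we prove that the limit stress-energy tensor is that of a
linear wave plus that of a stationary lorentzian varifold of codimension two.
For $k=1$ we obtain a stationary varifold of codimension one if $n\le2$, and a
stationary sum of varifolds of codimensions one and two if $n\ge3$. For $k=1$
we also remove three of the four assumptions in the rectifiability theorem of
Bellettini, Novaga and Orlandi. The remaining one is necessary and sufficient,
and it forces equipartition and integer multiplicity.
\end{abstract}

\section{Introduction}

The subject of this paper is the limit as $\eps\to0^+$ of solutions to
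\begin{equation}\label{eq}
\Box u+\frac1{\eps^2}\nabla W(u)=0,\qquad
u:\Omega\subset\R^{1+n}\to\R^k,\quad k\in\{1,2\},\quad n\ge k,
\end{equation}
where $\Box u=u_{tt}-\Delta u$ and the model potential is
$W(u)=\frac14(1-|u|^2)^2$. The equation describes domain walls if $k=1$ and
vortices if $k=2$. The formal expansions of Neu \cite{Neu} indicate that
these defects sweep out time-like minimal submanifolds of Minkowski
space-time. Jerrard \cite{J} proved this for well-prepared data, as long as
the submanifold is smooth; see \cite{EJ,dPJM} for finer descriptions when
$k=1$. For the elliptic and parabolic versions of \eqref{eq} there is a
theory which needs only an energy bound and allows for singularities
\cite{Il,HT,BBO,BOS}. It rests on monotonicity formulas and on the maximum
principle, which are not available for \eqref{eq}.

The only convergence result for \eqref{eq} past singularities that we know of
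is due to Bellettini, Novaga and Orlandi \cite{BNO1}, who follow the strategy
of \cite{AS}. Let $e,\ell,w,T$ be the limits of the rescaled energy,
lagrangian, potential energy and stress-energy tensor. They assume that
\begin{itemize}
\item[(A1)] $e$ is absolutely continuous with respect to $\ell$;
\item[(A2)] the $(n+1-k)$-dimensional density of $\ell$ exists and is
positive and finite $\ell$-a.e.;
\item[(A3)] the tensor $\Id-\eta\,dT/d\ell$ is space-like a.e.;
\item[(A4)] if $k=1$, equipartition holds, that is, $\ell=2w$.
\end{itemize}
They conclude that $\ell$ is the weight of a stationary rectifiable lorentzian
varifold of codimension $k$, and that $\eta T=P\ell$, where $P$ is the
lorentzian projection on its tangent space. Later \cite{BNO2} they developed
a general theory of lorentzian varifolds, motivated in part by the hope of
capturing the limits of \eqref{eq} which these assumptions exclude.

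We begin in Section \ref{secspecial} with some explicit solutions, which show
what can be expected. In Section \ref{secconv} we prove two theorems.

The first one (Theorem \ref{thmA}) uses none of (A1)--(A4). For $k=2$, in
every dimension, $T$ is the sum of the stress-energy tensors of a linear wave
and of a stationary varifold of codimension two in the sense of \cite{BNO2}.
This is a hyperbolic counterpart of the splitting found in \cite{BOS}. For
$k=1$ no linear wave appears, and the varifold has codimension one if $n\le2$.
If $n\ge3$ we have to allow for a component of codimension two.

The second one (Theorem \ref{thmB}) concerns rectifiability. For $k=1$,
assumption (A3) alone implies (A1), (A2), (A4) and the conclusion of
\cite{BNO1}, and it is also necessary. Moreover the multiplicity is an
integer, as in the elliptic case \cite{HT}. The result is pointwise: it
applies to the set where (A3) holds, whatever happens elsewhere.
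Rectifiability persists where (A3) fails by a small amount.

Monotonicity is replaced by a variant of the recent vanishing mass theorem of
Gennaioli and Rindler \cite{GR}, which we prove by their method of smoothing
with the heat flow. Our use of it to bound the density from below is close in
spirit to its use in \cite{FT}. The part of the energy which does not
concentrate is treated by adapting the div-curl lemma of Conti, Dolzmann and
M\"uller \cite{CDM}, and rectifiability is derived from \cite{ADHR}. At the
end we discuss the sharpness of the results and two questions left open.

\subsection{Notation}

We set $N=n+1$, $x=(x^0,\dots,x^n)$, $t=x^0$ and $\eta=\diag(-1,1,\dots,1)$.
The standard basis is $\ee_0,\dots,\ee_n$, and
$\langle a,b\rangle=a\cdot\eta b$. Norms, balls and the Hausdorff measures
$\HH^h$ are euclidean. We write $D$ for the full gradient and $\nabla$ for the
spatial one. The divergence of a matrix is taken row by row. A \emph{frame}
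is a system of Lorentz coordinates.

We assume that $W(u)=\wt W(|u|)$ is of class $C^3$, that $\wt W(1)=0$ and
$\wt W>0$ elsewhere, and that
\[
\lambda^2:=\wt W''(1)>0,\qquad \wt W'>0\text{ on }(1,\infty),\qquad
2\wt W(s)\le s\wt W'(s)\le C\wt W(s)\text{ for large }s.
\]
In particular $(|u|-1)^2\le CW(u)$. For $k=1$ we set
$\sigma=\int_{-1}^1\sqrt{2W}$, and $q$ is the solution of $q'=\sqrt{2W(q)}$
with $q(0)=0$.

A \emph{state} is a pair $Z=(M,w)$, where $M$ is a symmetric positive
semidefinite $N\times N$ matrix and $w\ge0$. Under changes of frame $M$
transforms as a quadratic form and $w$ as a scalar. We associate with $Z$ the
linear quantities
\[
\ell=\tfrac12\tr(M\eta)+w,\qquad e=\ell+M_{00}=\tfrac12\tr M+w,\qquad
S=\ell\,\Id-M\eta .
\]
Then $|Z|+|S|\le Ce$. If $M_{\rm sp}$ is the spatial block of $M$, we have
\begin{equation}\label{alg}
\tfrac12(S+S^{\mathsf T})=
\begin{pmatrix}e&0\\0&\ell\,\Id-M_{\rm sp}\end{pmatrix},\qquad
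\tr S=(n-1)\ell+2w .
\end{equation}
Let $c_\eps=\eps$ if $k=1$ and $c_\eps=1/|\log\eps|$ if $k=2$. A map $u_\eps$
defines a field of states $Z_\eps$ by
\[
M_{\eps,\alpha\beta}=c_\eps\,\partial_\alpha u_\eps\cdot\partial_\beta u_\eps,
\qquad w_\eps=c_\eps W(u_\eps)/\eps^2 .
\]
Then $\ell_\eps$ and $e_\eps$ are the rescaled lagrangian and energy, and
$S_\eps=\eta T_\eps$ is the stress-energy tensor with one index lowered.

By a \emph{solution} we mean a map $u_\eps\in H^1_\loc$, with
$W(u_\eps)\in L^1_\loc$, which satisfies \eqref{eq} and $\dv S_\eps=0$ in the
sense of distributions. The second identity is automatic for $C^2$ solutions.
By truncation, \eqref{eq} can be tested with compactly supported $H^1$ maps
bounded by $C(1+|u_\eps|)$.

\section{Special solutions}\label{secspecial}

\subsection{Rippled waves}\label{secripple}

Let $k=1$, $n\ge2$ and $g=x^n-f(t-x^1)$, with $f$ smooth. Then $\Box g=0$ and
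$\langle Dg,Dg\rangle=1$, so $u_\eps=q(g/\eps)$ solves \eqref{eq}. These are
the travelling waves of \cite{VV}. Choose $f(s)=\sqrt\eps\sin(s/\sqrt\eps)$.
Since $f'\rightharpoonup0$, $(f')^2\rightharpoonup\frac12$ and
$\int(q')^2=\sigma$, the limit of $Z_\eps$ satisfies
\begin{equation}\label{ripple}
\ell=2w=\sigma\HH^n\res\{x^n=0\},\qquad
M=\big(\ee_n\otimes\ee_n+\tfrac12\,\xi\otimes\xi\big)\ell,\qquad
\xi=\ee_0-\ee_1 .
\end{equation}

\subsection{Diffuse waves}\label{secdiffuse}

Let $k=1$, and let $u_\eps=u_\eps(t)$ solve \eqref{eq} with $u_\eps(0)=1$ and
$u_\eps'(0)^2=2/\eps$. Then $e_\eps\equiv1$.

Let now $k=2$ and $u_\eps=a_\eps\exp(i|\log\eps|^{1/2}x^1)$. This is a solution
if $\wt W'(a_\eps)=-\eps^2|\log\eps|a_\eps$, and this equation has a root
$a_\eps=1+O(\eps^2|\log\eps|)$. In the limit
\begin{equation}\label{phase}
M=\ee_1\otimes\ee_1\,dx,\qquad w=0,\qquad S=\tfrac12\diag(1,-1,1,\dots,1)\,dx .
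\end{equation}

\section{Convergence as $\eps\to0^+$}\label{secconv}

\subsection{The limit measures}

Let $u_\eps$ be solutions in an open set $\Omega\subset\R^N$, where $\eps\to0^+$
along a sequence. Our only standing assumption is
\begin{equation}\label{bound}
\sup_\eps\int_Ke_\eps\,dx<\infty\qquad\text{for every compact }K\subset\Omega .
\end{equation}
By conservation of energy, this follows from the bound on the initial data
assumed in \cite{BNO1}. Along a subsequence, $Z_\eps\,dx$ converges weakly to a
state-valued Radon measure $Z=(M,w)$. The associated measures $\ell,e,S$ are
the limits of $\ell_\eps,e_\eps,S_\eps$, and $\dv S=0$. A tilde will denote
densities with respect to $e$, as in $\wt Z=dZ/de$.

If $k=2$ we set $u_\eps^*=u_\eps/\max(1,|u_\eps|)$ and
$p_\eps=\sqrt{c_\eps}\,u_\eps^*\times Du_\eps^*$. Since
$p_\eps\otimes p_\eps\le M_\eps$, we may assume that $p_\eps\rightharpoonup p$
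in $L^2_\loc$. If $k=1$ we set $p_\eps=p=0$. By lower semicontinuity,
\[
\wh Z=(\wh M,w):=(M-p\otimes p\,dx,\ w)
\]
is again a state-valued measure. We write $\wh\ell=\ell(\wh Z)$ and
$\wh S=S(\wh Z)$.

For $\delta\ge0$ we define
\[
\Gamma_\delta=\{x\in\Omega:\text{ in some frame the state }\wt Z(x)
\text{ satisfies }M_{00}\le\delta e\}.
\]
The tensor in (A3) is $(dM/d\ell)\eta$. As in the model case considered in
\cite{BNO1}, which has rank one, being space-like means that its nonzero values
are space-like. This holds exactly when the kernel of $\wt M$ contains a
time-like vector. We can therefore state (A3), without reference to (A1) and
(A2), as
\begin{equation}\tag{A3}
e(\Omega\setminus\Gamma_0)=0 .
\end{equation}

\subsection{Lorentzian varifolds}

The lorentzian projection associated with a time-like subspace of codimension
$k$ is $P=\Id-\sum_{i=1}^k\nu_i\otimes\eta\nu_i$, where the $\nu_i$ are normal
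covectors with $\langle\nu_i,\nu_j\rangle=\delta_{ij}$. Let $\GG_k$ be the
closure of the set of matrices $P/P_{00}$. It is compact, and it contains the
\emph{null matrices} $-\xi\otimes\eta\xi$, where $\xi_0=1$ and
$\langle\xi,\xi\rangle=0$. Up to transposition, the following definition is
that of \cite{BNO2}.

\begin{Definition}
A lorentzian varifold of codimension $k$ is a positive Radon measure $V$ on
$\Omega\times\GG_k$. Its stress-energy tensor is the measure
$S_V(B)=\int_{B\times\GG_k}Q\,dV(x,Q)$. The varifold is stationary if
$\dv S_V=0$.
\end{Definition}

The rectifiable varifold $(\ell,\delta_P)$ of \cite{BNO1} corresponds to
$S_V=P\ell$. We denote by $\CC_k$ the convex cone generated by $\GG_k$. It is
invariant under changes of frame. Since $Q_{00}=1$ on $\GG_k$, the cones
$\CC_k$ and $\CC_1+\CC_2$ are closed.

\subsection{Main results}

\begin{Theorem}\label{thmA}
Assume \eqref{bound}.
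\begin{itemize}
\item[(i)] Let $k=2$. Then locally $p=D\varphi$ with $\Box\varphi=0$, and there
is a stationary lorentzian varifold $V$ of codimension two such that
\[
S=\big(\tfrac12\langle p,p\rangle\Id-p\otimes\eta p\big)\,dx+S_V .
\]
\item[(ii)] Let $k=1$. If $n\le2$, or if $\ell\le2w$, then $S=S_V$ for a
stationary lorentzian varifold $V$ of codimension one. In the remaining cases
$S=S_{V_1}+S_{V_2}$, where $V_1$ and $V_2$ are lorentzian varifolds of
codimensions one and two, whose sum is thus stationary.
\end{itemize}
\end{Theorem}

A measure is called $h$-rectifiable if it is absolutely continuous with
respect to $\HH^h$ and concentrated on a countably $h$-rectifiable set.

\begin{Theorem}\label{thmB}
Assume \eqref{bound}.
\begin{itemize}
\item[(i)] Let $k=1$. There is $\delta=\delta(n,W)>0$ such that
$e\res\Gamma_\delta$ is $n$-rectifiable, with time-like tangent spaces. On
$\Gamma_0$ we have
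\[
S=P\ell,\qquad \ell=2w=\sigma\theta\mu,
\]
where $P$ is the lorentzian projection on the tangent space, $\mu$ is the
Minkowski area on a countably $n$-rectifiable set, and $\theta$ takes positive
integer values.

In particular, {\rm(A3)} holds if and only if $S=P\ell$ with $(\ell,\delta_P)$
a stationary rectifiable lorentzian varifold of codimension one. In that case
{\rm(A1)}, {\rm(A2)} and {\rm(A4)} hold too.
\item[(ii)] Let $k=2$, and let $\Sigma$ be the set of $x\in\Gamma_0$ with
$\limsup_{r\to0}r^{1-n}e(B_r(x))>0$. Then $e\res\Sigma$ is
$(n-1)$-rectifiable with time-like tangent spaces, and $S=P\ell$, $w=0$ on
$\Sigma$.
\end{itemize}
\end{Theorem}

Theorem \ref{thmB} contains both parts of the main theorem of \cite{BNO1}.
Its part (ii) is a short consequence of \cite{ADHR}, included for comparison.
We prove Theorem \ref{thmA} in Sections \ref{secconc}--\ref{secA}, and Theorem
\ref{thmB} in Sections \ref{secmicro} and \ref{secB}.

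\subsection{Concentrations of the stress-energy tensor}\label{secconc}

The next lemma is a version of the main estimate of \cite[Section 3]{GR}. It
allows for a constraint on the values and for an equi-integrable remainder.

\begin{Lemma}\label{lemconc}
Let $K$ be a closed convex cone in a finite-dimensional space $X$, and let
$A:X\to\R^{d\times d}$ be linear. Let $\chi:X\to\R$ be concave and positively
$1$-homogeneous, with $\chi\le0$ on $\{Z\in K:\det A(Z)=0\}$. Let $\rho_j\ge0$
be compactly supported and bounded in $L^1(\R^d)$, and let $Z_j:\R^d\to K$
satisfy
\[
|Z_j|+|\dv A(Z_j)|\le C\rho_j .
\]
If $|F_j|\to0$ and $\rho_j\one_{\R^d\setminus F_j}$ is equi-integrable, then
$\limsup_j\int_{F_j}\chi(Z_j)\le0$.
\end{Lemma}

\begin{proof}
For $\tau\in(0,1]$ set $r=\exp(\tau\Delta)\rho_j$, $s=\log r$ and
$B=\exp(\tau\Delta)Z_j/r$. Then $B\in K$ and $|B|\le C$. From
$|\dv(rA(B))|\le Cr$ we get
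\begin{equation}\label{ADs}
|A(B)Ds|\le C(|DB|+1).
\end{equation}
The operator $\partial_\tau-\Delta-2Ds\cdot D$ sends $B$ to $0$ and $s$ to
$-|Ds|^2$. Hence, for smooth $\Phi$ with bounded derivatives,
\begin{equation}\label{heat}
\begin{gathered}
\frac d{d\tau}\int r\,\Phi(s,B)=-\int r\,I_\Phi,\\
I_\Phi=(\Phi_s+\Phi_{ss})|Ds|^2+\sum_a\big(2\partial_as\,\Phi_{sB}\cdot
\partial_aB+\Phi_{BB}(\partial_aB,\partial_aB)\big).
\end{gathered}
\end{equation}
The choice $\Phi=|B|^2$ gives $\int_0^1\!\int r|DB|^2\le C$.

Fix $\kappa>0$ and a smooth concave function $\chi_\kappa$ with
$|\chi_\kappa-(\chi-\kappa)|\le\kappa/4$. For $L\ge2$ let
$g(s)=(1+\exp(L-s/L))^{-1}$, so that $0<g'\le1/L$ and $|g''|\le g'/2$. For
$\Phi=g(s)\chi_\kappa(B)$, concavity gives
\[
I_\Phi\le\chi_\kappa(B)(g'+g'')|Ds|^2+C_\kappa g'|Ds||DB| .
\]
Where $\chi_\kappa(B)\le-\kappa/2$, Young's inequality bounds this by
$C_\kappa g'|DB|^2$. Elsewhere $B$ lies in a compact set on which $A$ is
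invertible, so $|Ds|\le C_\kappa(|DB|+1)$ by \eqref{ADs}. In both cases
$I_\Phi\le C_\kappa(|DB|^2+1)/L$. At $\tau=1$ we have $s\le C$. Integrating
\eqref{heat} over $(0,1)$ we therefore find
\[
\int g(\log\rho_j)\chi(Z_j)\le C\kappa+Cg(C)+C_\kappa/L .
\]
For fixed $L$ we have $\int_{F_j}(1-g(\log\rho_j))\rho_j\to0$, because
$|F_j|\to0$ and $g(+\infty)=1$. By equi-integrability,
$\int_{\R^d\setminus F_j}g(\log\rho_j)\rho_j\to0$ as $L\to\infty$, uniformly in
$j$. We conclude by letting $j\to\infty$, then $L\to\infty$, then $\kappa\to0$.
\end{proof}

\subsection{Bounds for the lagrangian}

Let $d=N+1-k$. If $k=2$ we write $x=(y,z)$, with $y\in\R^d$ and $z=x^n$. If
$k=1$ we write $x=y$, and integrals in $z$ are to be omitted. The reason for
this choice is that a defect of codimension $k$ has a small projection on
$\R^d$.

Fix a coordinate cube $Q\Subset\Omega$ and $\psi\in C_c^\infty(Q)$, and set
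$\rho_\eps(y)=\int\one_Qe_\eps\,dz$. By the biting lemma, along a subsequence
there are sets $F_\eps\subset\R^d$ such that $|F_\eps|\to0$ and
$\rho_\eps\one_{\R^d\setminus F_\eps}$ is equi-integrable. Let
$G_\eps=\{(y,z)\in Q:y\notin F_\eps\}$.

Fix also a smooth function $\zeta$ with $0\le\zeta'\le1$, equal to $s-1$ near
$s=1$, and constant near $0$ and on $[2,\infty)$. Since
$|\lambda^2\zeta-\zeta'\wt W'|\le C\wt W$, the chain rule shows that
$m=\zeta(|u_\eps|)$ satisfies
\begin{equation}\label{KG}
\Box m+\frac{\lambda^2}{\eps^2}m=f_\eps,\qquad
c_\eps\Big(|f_\eps|+|Dm|^2+\frac{m^2}{\eps^2}\Big)\le Ce_\eps .
\end{equation}

\begin{Lemma}\label{lemdiff}
We have $\curl p=0$, $\dv(\eta p)=0$, and
$\int_{G_\eps}\psi^2\ell_\eps\to\frac12\int\psi^2\langle p,p\rangle$.
\end{Lemma}

\begin{proof}
\emph{Step 1: a div-curl argument.} Put $[f](y)=(\int\one_Q|f|^2dz)^{1/2}$, and
call a sequence of functions \emph{negligible} if this quantity tends to $0$ in
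measure. Let $a_\eps,b_\eps$ be supported in $Q$, with
$|a_\eps|^2+|b_\eps|^2\le C(e_\eps+|p|^2)$. Let $\Pi_\eps$ be orthogonal
projections in $L^2$, given by Fourier multipliers which satisfy the Mikhlin
estimates uniformly. We claim that
\begin{equation}\label{divcurl}
(\Id-\Pi_\eps)a_\eps\text{ and }\Pi_\eps b_\eps\text{ negligible}
\quad\Longrightarrow\quad\int_{G_\eps}a_\eps\cdot b_\eps\to0 .
\end{equation}
Set $a'=a_\eps\one_{G_\eps}$ and $b'=b_\eps\one_{G_\eps}$. Since $|F_\eps|\to0$,
both $a_\eps-a'$ and $b_\eps-b'$ tend to $0$ in $L^1(\R^d;L^2_z)$. By the
Calder\'on--Zygmund theorem for functions with values in a Hilbert space
\cite{BCP}, the $\Pi_\eps$ are uniformly of weak type $(1,1)$ on this space.
Hence $(\Id-\Pi_\eps)a'$ and $\Pi_\eps b'$ are negligible, and they are bounded
in $L^2$. As $[a']^2$ and $[b']^2$ are equi-integrable,
\[
\int a'\cdot b'=\int a'\cdot\Pi_\eps b'+\int(\Id-\Pi_\eps)a'\cdot b'\to0 .
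\]

\emph{Step 2: the modulus.} Let $v=\sqrt{c_\eps}\,\psi m$,
$a_\eps=(Dv,\lambda v/\eps)$ and $b_\eps=(\eta Dv,\lambda v/\eps)$. Let
$\Pi_\eps$ be the projection on $\{(D\phi,\lambda\phi/\eps):\phi\in H^1(\R^N)\}$.
Its symbol is a dilate of a fixed Mikhlin symbol. We have
$\Pi_\eps a_\eps=a_\eps$ and
\[
\Pi_\eps b_\eps=(D,\lambda/\eps)\,(-\Delta_{\R^N}+\lambda^2/\eps^2)^{-1}
\big(\Box v+\lambda^2v/\eps^2\big).
\]
The last bracket is the sum of a term bounded in $L^2$ and of
$\sqrt{c_\eps}\,\psi f_\eps$, which is $O(c_\eps^{-1/2})$ in $L^1$. The operator
acting on it has norm $O(\eps)$ on $L^2$. Its kernel is bounded by
$C|x|^{1-N}\exp(-|x|/C\eps)$, and so has norm $O(\eps^{1/k})$ in
$L^1(\R^d;L^2_z)$. Since $\eps^{1/k}c_\eps^{-1/2}\to0$, Minkowski's inequality
shows that $\Pi_\eps b_\eps$ is negligible. The terms of $a_\eps\cdot b_\eps$
containing $D\psi$ are $O(\eps)$ in $L^1$, so \eqref{divcurl} gives
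\begin{equation}\label{mod}
c_\eps\int_{G_\eps}\psi^2\big(\langle Dm,Dm\rangle+\lambda^2m^2/\eps^2\big)\to0 .
\end{equation}

\emph{Step 3: the phase} ($k=2$). The one-dimensional Sobolev inequality gives,
in $Q$,
\begin{equation}\label{lines}
\sup_z\,(|u_\eps(y,z)|-1)^2\le C\eps|\log\eps|\,\rho_\eps(y).
\end{equation}
The field $R_\eps=p_\eps-\sqrt{c_\eps}\,u_\eps\times Du_\eps$ is bounded by
$2\sqrt{c_\eps}(|u_\eps|-1)^+|Du_\eps|$. Thus
$[R_\eps]\le C(\eps|\log\eps|)^{1/2}\rho_\eps\to0$ in $L^1$. Taking the cross
product of \eqref{eq} with $u_\eps$ gives $\dv\eta(p_\eps-R_\eps)=0$. Hence
$\dv(\eta p)=0$.

The Jacobian theorem of Jerrard and Soner \cite{JS} states that maps with
Ginzburg--Landau energy $O(|\log\eps|)$ have Jacobians which are precompact in
$(C_c^{0,\alpha})^*$, for all $\alpha\in(0,1]$. It applies to $u^*_\eps$ in
space-time, and shows that $\curl p_\eps=O(\sqrt{c_\eps})$ in
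$(C_c^{0,1/2}(Q))^*$. In particular $\curl p=0$.

Let $a_\eps=\psi(p_\eps-p)$ and $b_\eps=\eta a_\eps$, and let $\Pi$ be the
projection on gradients. Then $(\Id-\Pi)a_\eps$ and $\Pi b_\eps$ are the
convolutions of
\[
\curl a_\eps=\psi\curl p_\eps+D\psi\wedge(p_\eps-p),\qquad
\dv b_\eps=\dv(\psi\eta R_\eps)+\langle D\psi,p_\eps-p-R_\eps\rangle
\]
with kernels which are homogeneous of degree $1-N$. The terms with $p_\eps-p$
give contributions tending to $0$ in $L^2(Q)$, by Rellich's theorem. Those with
$R_\eps$ are negligible, by the weak type estimate and by Minkowski's
inequality respectively. Finally, if $f$ is supported in $Q$ and $[f]\le1$, then
$\int_{B_r(x)}|f|\le Cr^{N-1/2}$ for all balls. By Morrey's estimate, the
convolution of $f$ with such a kernel is bounded in $C^{0,1/2}(Q)$. By duality,
the contribution of $\psi\curl p_\eps$ is $O(\sqrt{c_\eps})$ in the norm
$\int[\,\cdot\,]\,dy$. So \eqref{divcurl} applies. Since
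$p_\eps\one_{G_\eps}\rightharpoonup p$ in $L^2(Q)$, it gives
\begin{equation}\label{pha}
\int_{G_\eps}\psi^2\langle p_\eps,p_\eps\rangle\to\int\psi^2\langle p,p\rangle .
\end{equation}

\emph{Step 4.} The difference
\[
2\ell_\eps-c_\eps\big(\langle Dm,Dm\rangle+\lambda^2m^2/\eps^2\big)
-\langle p_\eps,p_\eps\rangle
\]
is bounded by $Ce_\eps$ everywhere. For small $\delta$, it is bounded by
$C\delta e_\eps$ where $||u_\eps|-1|\le\delta$. The projection on $\R^d$ of the
rest of $Q$ has measure tending to $0$, by \eqref{bound} if $k=1$ and by
\eqref{lines} if $k=2$. By equi-integrability the difference tends to $0$ in
$L^1(G_\eps)$, and we conclude by \eqref{mod} and \eqref{pha}.
\end{proof}

Let $A(Z)$ be the upper left $d\times d$ block of $S(Z)$. We call a state
\emph{flat} if $\ell=0$ or $\det A(Z)=0$.

\begin{Proposition}\label{propflat}
If a linear function $\chi$ is nonpositive on flat states, then the measure
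$\chi(\wh Z)$ is nonpositive. In particular $\wh Z$ satisfies, in every frame,
the inequalities
\begin{equation}\label{ineq1}
0\le\ell\le\sum_{i=1}^{n+1-k}M_{ii}.
\end{equation}
\end{Proposition}

\begin{proof}
Since $\dv S_\eps=0$, the fields $y\mapsto\int\psi^2Z_\eps\,dz$ satisfy the
assumptions of Lemma \ref{lemconc}, with $K$ the cone of states. Hence
$\limsup\int_{Q\setminus G_\eps}\psi^2\chi(Z_\eps)\le0$. Any limit point of
\[
\int_{G_\eps}\psi^2Z_\eps-\int\psi^2(p\otimes p,0)
\]
is a state, by lower semicontinuity. It has $\ell=0$ by Lemma \ref{lemdiff}, so
$\chi$ is nonpositive on it. Adding up, $\int\psi^2d\chi(\wh Z)\le0$.

It remains to check \eqref{ineq1} for a flat state with $\ell\ne0$. Let $M^d$ be
the upper left $d\times d$ block of $M$. There is $\nu\in\R^d\setminus\{0\}$
with $M^d\eta\nu=\ell\nu$, and so
$\eta\nu\cdot M^d\eta\nu=\ell\langle\nu,\nu\rangle$. If $\nu$ were null,
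positivity would give $M^d\eta\nu=0$ and $\ell=0$. If $\nu$ were time-like, then
$e=\ell+M_{00}$ would vanish in a frame with time axis $\eta\nu$, and $Z=0$. We
can thus normalize $\langle\nu,\nu\rangle=1$. Then $\ell>0$ and, by the
Cauchy--Schwarz inequality for $M^d$,
\begin{equation}\label{flat}
M^d=\ell\,\nu\otimes\nu+M',\qquad M'\ge0,\qquad M'\eta\nu=0 .
\end{equation}
Since $\sum_{i\ge1}\nu_i^2\ge1$, this implies \eqref{ineq1}.
\end{proof}

\subsection{A bound for the potential energy}

For $k=2$ one more inequality is needed. We obtain it by cutting out the
vortex cores with a capacitary potential.

\begin{Proposition}\label{proppot}
If $k=2$, then $\wh Z$ satisfies, in every frame, the inequality
\begin{equation}\label{ineq2}
2w\le(n-1)M_{00}.
\end{equation}
\end{Proposition}

\begin{proof}
Fix $0\le\psi\in C_c^\infty(Q)$, small numbers $\alpha,\delta>0$ and large
numbers $L,R$. Constants written $C$ do not depend on these four numbers. Let
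$\bar m$ be the mollification of $m$ at scale $\eps/R$, and let
$K_\eps=\{x\in{\rm spt}\,\psi:|\bar m(x)|\ge\delta\}$. For $x\in K_\eps$,
\eqref{KG} gives $\int_{B_\eps(x)}e_\eps\ge c(R,\delta)\eps^{n-1}/|\log\eps|$.
Hence $K_\eps$ is covered by at most $C(R,\delta)|\log\eps|\eps^{1-n}$ balls of
radius $2\eps$. Let $K'_\eps$ be the union of the concentric closed balls of
radius $2R\eps$.

\emph{Step 1: near $K_\eps$.} Let $s=n-1+\alpha$, so that $N-2<s<N$. In this
range the equilibrium measure of a compact set for the kernel $|x|^{-s}$ has
potential at most $1$ everywhere, and equal to $1$ a.e.\ on the set. Its mass
is the capacity, which is subadditive and equals $Cr^s$ for a ball of radius
$r$ \cite[Chapter II]{La}. Let $\kappa$ be the equilibrium measure of
$K'_\eps$, mollified at scale $R\eps$. Its mass $\|\kappa\|$ is
$O(\eps^\alpha|\log\eps|)$. Set
\[
U=\kappa*|x|^{-s},\qquad X=\kappa*(x|x|^{-s}).
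\]
Then $0\le U\le1$, $U=1$ on $K_\eps$, $|DU|\le C/(R\eps)$, and $U\to0$ in
$L^1_\loc$. Moreover $|X|\le rU+r^{1-s}\|\kappa\|$ for every $r>0$, so
$X\to0$ uniformly.

By \eqref{alg}, $\xi\cdot S_\eps\xi\le e_\eps$ for unit vectors $\xi$. Since
$D(x|x|^{-s})=|x|^{-s}(\Id-s\,x\otimes x/|x|^2)$, we get
\[
S_\eps:DX\ge U(\tr S_\eps-se_\eps)
=U\big(2w_\eps-(n-1)M_{\eps,00}-\alpha e_\eps\big).
\]
Testing $\dv S_\eps=0$ with $\psi X$ gives
\begin{equation}\label{inner}
2\int\psi Uw_\eps\le(n-1)\int\psi UM_{\eps,00}+C\alpha+o(1).
\end{equation}

\emph{Step 2: away from $K_\eps$.} Let $\phi=\psi(1-U)$. For small $\eps$ we
have $|D\phi|\le C/(R\eps)$, and $|\bar m|<\delta$ where $\phi>0$. We mollify
\eqref{KG}, test it with $c_\eps\phi\bar m$, drop the term $|\nabla\bar m|^2$,
and apply Jensen's inequality to $\bar m_t^2$. Using also
$c_\eps\int_Q|m-\bar m|^2\le C\eps^2/R^2$, we find
\[
c_\eps\int\phi\,\lambda^2m^2/\eps^2\le c_\eps\int\phi\,m_t^2+C(\delta+1/R).
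\]
Where $|m|\le2\delta$ we have $2W(u_\eps)\le(1+C\delta)\lambda^2m^2$. On the set
$\{\phi>0,\ |m|>2\delta\}$ we have $|m-\bar m|>\delta$, so its measure is at
most $C\eps^2/(c_\eps\delta^2R^2)$. Therefore
\[
2\int_{\{|u_\eps|\le L\}}\phi w_\eps\le c_\eps\int\phi\,m_t^2
+C(\delta+1/R)+\frac{C(L)}{\delta^2R^2}.
\]
Next let $g(u)=(1-2/|u|)^+u$. Its differential is symmetric, lies between $0$
and $\Id$, and vanishes for $|u|<2$. Also $|g|^2\le CW$ and
$g\cdot\nabla W\ge2(1-2/L)W\one_{\{|u|>L\}}$. Testing \eqref{eq} with
$c_\eps\phi\,g(u_\eps)$ we get
\[
2\int_{\{|u_\eps|>L\}}\phi w_\eps\le\int_{\{|u_\eps|>2\}}\phi M_{\eps,00}
+C(1/L+1/R).
\]
Now $m_t=0$ where $|u_\eps|>2$, and
$c_\eps m_t^2\le M_{\eps,00}-p_{\eps,0}^2$ everywhere. Hence
\begin{equation}\label{outer}
2\int\phi w_\eps\le\int\phi\big(M_{\eps,00}-p_{\eps,0}^2\one_{\{|u_\eps|\le2\}}\big)
+C\Big(\delta+\frac1R+\frac1L\Big)+\frac{C(L)}{\delta^2R^2}.
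\end{equation}
The integrand on the right is nonnegative, so we may multiply it by $n-1\ge1$.
Since $\phi\one_{\{|u_\eps|\le2\}}\to\psi$ boundedly in measure, we have
$\liminf\int\phi\,p_{\eps,0}^2\one_{\{|u_\eps|\le2\}}\ge\int\psi p_0^2$. We add
\eqref{inner} and \eqref{outer}, and let $\eps\to0$, then $R\to\infty$, and
finally $L\to\infty$ and $\alpha,\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{secA}

\begin{Lemma}\label{lemalg}
Let $Z$ be a state satisfying \eqref{ineq1} in every frame. Suppose that either
$k=1$ and $\ell\le2w$, or $k=2$ and \eqref{ineq2} holds in every frame. Then
$S(Z)\in\CC_k$.
\end{Lemma}

\begin{proof}
Adding to $M$ a positive multiple of $\diag(n,1,\dots,1)$ preserves $\ell$ and
the hypotheses. As $\CC_k$ is closed, we may assume that $M$ is positive
definite. Then $M$ is diagonal in a suitable frame. Let $\tau=\tr S/(n+1-k)$
and write
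\[
S=\diag(\tau+b_0,\tau-b_1,\dots,\tau-b_n),\qquad\text{so that}\quad
\sum_{i\ge1}b_i=k\tau+b_0 .
\]
By \eqref{alg}, $\tau-\ell$ equals $(2w-\ell)/n$ if $k=1$, and $2w/(n-1)$ if
$k=2$. For $k=1$ the upper bound in \eqref{ineq1} reads $2w-\ell\le M_{00}$. So
in both cases $0\le\tau-\ell\le M_{00}$. It follows that $\tau$,
$b_0=M_{00}-(\tau-\ell)$ and $b_i=M_{ii}+\tau-\ell$ are nonnegative.

We claim that $\sum_{i\ge1}\min(b_i,\tau)\ge k\tau$. This is clear if none of
$b_1,\dots,b_n$ exceeds $\tau$, or if at least $k$ of them do. Otherwise $k=2$
and, say, only $b_n$ does. Then \eqref{ineq1} gives
$b_1+\dots+b_{n-1}\ge\ell+(n-1)(\tau-\ell)\ge\tau$, which proves the claim.

Choose $0\le b_i'\le\min(b_i,\tau)$ with $\sum_{i\ge1}b_i'=k\tau$. Then
$\diag(\tau,\tau-b_1',\dots,\tau-b_n')$ is $\tau$ times a convex combination of
projections on time-like coordinate subspaces of codimension $k$. Since
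$\sum_{i\ge1}(b_i-b_i')=b_0$, the rest of $S$ is a nonnegative combination of
the null matrices with $\xi=\ee_0\pm\ee_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
It is enough to show that $\wh S(B)$ belongs to the appropriate cone for every
Borel set $B\Subset\Omega$. Indeed, $\wh S(B)$ is then the first moment of a
positive measure $\pi_B$ of mass $\wh S_{00}(B)$ on $\GG_k$, or on the disjoint
union of $\GG_1$ and $\GG_2$. Take locally finite partitions of $\Omega$ with
mesh tending to $0$, and points $x_B\in B$. Any weak limit $V$ of
$\sum_B\delta_{x_B}\otimes\pi_B$ satisfies $S_V=\wh S$.

\emph{Case (i): $k=2$.} Propositions \ref{propflat} and \ref{proppot} and Lemma
\ref{lemalg} give $\wh S(B)\in\CC_2$. By Lemma \ref{lemdiff}, $p$ is locally
the gradient of a solution of $\Box\varphi=0$. Mollifying $\varphi$, we see
that $S-\wh S$ is divergence free. Hence $V$ is stationary.

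\emph{Case (ii): $k=1$.} If $\ell\le2w$, we use Proposition \ref{propflat} and
Lemma \ref{lemalg}. In general, by Proposition \ref{propflat} and the
Hahn--Banach theorem, $Z(B)$ lies in the closed convex cone generated by the
flat states. So we need only consider a flat state. It satisfies \eqref{ineq1}
in every frame, and by Lemma \ref{lemalg} we may assume that $\ell>2w$.

In \eqref{flat} we then have $\tr(M'\eta)=\ell-2w>0$, which is impossible if
$n=1$. If $n\ge2$, choose a frame in which $\nu=\ee_n$. After adding a small
multiple of $\diag(n-1,1,\dots,1,0)$ to $M$, we can also make $M$ diagonal.
Since $\sum_{i=1}^{n-1}M_{ii}=\ell-2w+M_{00}$, there are $0\le\beta_i\le M_{ii}$
with $\sum_{i=1}^{n-1}\beta_i=\ell-2w$. Then
\[
Z=2w\,(\ee_n\otimes\ee_n,\tfrac12)
+\sum_{i=1}^{n-1}\beta_i\,(\ee_i\otimes\ee_i+\ee_n\otimes\ee_n,0)+Z',
\]
where $Z'$ is a state with $\ell=0$. The map $S$ sends the first and last terms
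into $\CC_1$, and the sum into $\CC_2$. If $n=2$, the image of the sum is a
multiple of $\diag(1,0,0)=S(\ee_0\otimes\ee_0,\frac12)$. This state has
$\ell=0$, so its image belongs to $\CC_1$ by Lemma \ref{lemalg}.
\end{proof}

\subsection{Solutions with small kinetic energy}\label{secmicro}

In this section $k=1$. For a solution $v$ of \eqref{eq} with $\eps=1$, let
$e(v)=\frac12|Dv|^2+W(v)$ and $E(v)=\int_{B_1}e(v)$. Let
$\gamma(x)=(1+|x|)^{-N-1}$. We say that $v$ is \emph{$(\Lambda,R)$-good} if
\[
\int_{B_R}\gamma\,e(v)<\Lambda E(v)\qquad\text{and}\qquad
\int_{B_R}v_t^2<E(v)/R .
\]
If $v$ is not good, then
\begin{equation}\label{bad}
E(v)\le\frac1\Lambda\int_{B_R}\gamma\,e(v)+R\int_{B_R}v_t^2 .
\end{equation}

\begin{Lemma}\label{lemmicro}
Let $v_j$ be $(\Lambda,R_j)$-good, with $R_j\to\infty$. Along a subsequence,
$v_j\to U$ in $H^1_\loc(\R^N)$ and $W(v_j)\to W(U)$ in $L^1_\loc$, where $U$ is
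a solution independent of $t$, with $|U|\le1$ and $E(U)>0$.
\end{Lemma}

\begin{proof}
Put $E_j=E(v_j)$. We may assume that the same $a\in\{\pm1\}$ is closest to the
mean of $v_j$ on $B_1$ for all $j$. The Poincar\'e inequality and the bound
$(|s|-1)^2\le CW(s)$ give
\begin{equation}\label{poly}
\int_{B_r}\big(e(v_j)+(v_j-a)^2\big)\le C(\Lambda)\,r^{2N+3}E_j
\qquad\text{for }1\le r\le R_j .
\end{equation}
There is a bounded set $I\subset\R$, at positive distance from $a$, such that
\[
(s-a)W'(s)\ge c\big(W(s)+(s-a)^2\big)-C(s-a)^2\one_I(s).
\]
We test the equation with $\omega^2(v_j-a)$, where
$\omega=(\exp(-\beta|x|)-\exp(-\beta R_j))^+$. Note that
$|D\omega|\le\beta\omega+\beta\exp(-\beta R_j)$. For $\beta$ small and fixed,
the error due to the first term is absorbed. The error due to the second is
$o(E_j)$ by \eqref{poly}, and so is the integral of $(\partial_tv_j)^2$. We
obtain
\[
E_j\le o(E_j)+C\int\omega^2(v_j-a)^2\one_I(v_j).
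\]
The integral is bounded, hence so is $E_j$. Suppose that $E_j\to0$ along a
subsequence. Then $\one_I(v_j)\to0$ locally in measure. By \eqref{poly}, the
functions $\omega(v_j-a)/\sqrt{E_j}$ are precompact in $L^2(\R^N)$. So the
integral is $o(E_j)$, a contradiction.

We may therefore assume that $E_j$ has a positive limit, and that $v_j\to U$
weakly in $H^1_\loc$ and a.e., with $U_t=0$. As
$|W'(s)|\le C(1+W(s))/(1+|s|)$, we have $W'(v_j)\to W'(U)$ in $L^1_\loc$. Thus
$\Delta U=W'(U)$. Since $W'(s)\ge c(s-1)$ for $s\ge1$, testing with
$\omega^2(U-1)^+$ and using \eqref{poly} shows that $U\le1$. Similarly
$U\ge-1$.

Finally we test the difference of the equations for $v_j$ and $U$ with
$\phi(v_j-U)$, where $0\le\phi\in C_c^\infty$. This gives
\[
\int\phi\Big(|\nabla(v_j-U)|^2+(W'(v_j)-W'(U))(v_j-U)\Big)\to0 .
\]
The second term is at least $cW(v_j)$ where $|v_j|$ exceeds a large constant,
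and tends to zero boundedly elsewhere. The strong convergence follows.
\end{proof}

Modica's inequality \cite{Mo} states that bounded entire solutions of
$\Delta U=W'(U)$ satisfy $\frac12|\nabla U|^2\le W(U)$. By Lemma
\ref{lemmicro}, for every $\Lambda$ there are therefore $R_\Lambda$ and
$c_\Lambda>0$ such that every $(\Lambda,R_\Lambda)$-good solution satisfies
\begin{equation}\label{good}
E(v)\ge c_\Lambda,\qquad
\int_{B_1}\big(\tfrac12|Dv|^2-W(v)\big)^+\le E(v)/\Lambda .
\end{equation}

\begin{Proposition}\label{propclear}
Let $u_j$ be solutions in $B_2$ with $\eps=\eps_j\to0$. Suppose that
$a_j=\int_{B_2}e_j$ is positive and finite, and that
$\int_{B_2}M_{j,00}=o(a_j)$. Then:
\begin{itemize}
\item[(i)] $\int_{B_{3/2}}(\tr M_{j,\rm sp}-\ell_j)^+=o(a_j)$;
\item[(ii)] if $a_j\to0$, then $\int_{B_1}e_j=o(a_j)$.
\end{itemize}
\end{Proposition}

\begin{proof}
For $x\in B_{7/4}$ let $v^x=u_j(x+\eps\,\cdot\,)$, so that
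$\eps^nE(v^x)=\int_{B_\eps(x)}e_j$. Let $G$ be the set of $x$ for which $v^x$ is
$(\Lambda,R_\Lambda)$-good. By \eqref{bad} and Fubini's theorem,
\begin{equation}\label{badmass}
\frac1\eps\int_{B_{7/4}\setminus G}E(v^x)\,dx\le\frac C\Lambda\,a_j+o(a_j).
\end{equation}
We have $\tr M_{j,\rm sp}-\ell_j=\frac\eps2|Du_j|^2-W(u_j)/\eps$. Averaging its
positive part over the balls $B_\eps(x)$, and using \eqref{good} and
\eqref{badmass}, we bound the integral in (i) by $Ca_j/\Lambda+o(a_j)$. This
proves (i).

Let $G'$ be the $\eps$-neighbourhood of $G$. By \eqref{badmass}, the energy in
$B_{3/2}\setminus G'$ is at most $Ca_j/\Lambda+o(a_j)$. By \eqref{good}, $G'$ is
covered by at most $a_j/(c_\Lambda\eps^n)$ balls of radius $3\eps$. Assume that
$a_j\to0$, and let $\Lambda=\Lambda_j\to\infty$ slowly enough. Then the energy
in $B_{3/2}\setminus G'$ is $o(a_j)$, and the projections of $G'$ on the
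coordinate hyperplanes have measure tending to $0$.

For an $n\times n$ matrix $A$ let $\chi(A)=\min_{|\xi|=1}\xi\cdot A\xi$. This
function is concave, positively $1$-homogeneous, and nonpositive on singular
matrices. For $1\le i\le n$, let $S_j^{(i)}$ be $S_j$ without its $i$-th row
and column. Take $0\le\psi\in C_c^\infty(B_{3/2})$ with $\psi=1$ on $B_1$. We
apply Lemma \ref{lemconc} with $K=\R^{n\times n}$, with $F_j$ the projection of
$G'$ along $\ee_i$, and with
\[
Z_j=\frac1{a_j}\int\psi S_j^{(i)}dx^i,\qquad
\rho_j=\frac1{a_j}\int\one_{B_{3/2}}e_j\,dx^i .
\]
Together with Jensen's inequality, it gives $\int\psi\chi(S_j^{(i)})\le o(a_j)$.
On the other hand $\chi(S^{(i)})\ge\ell-\tr M_{\rm sp}+M_{ii}$ by \eqref{alg},
and therefore
\[
\sum_{i=1}^n\chi(S_j^{(i)})\ge e_j-M_{j,00}-(n-1)(\tr M_{j,\rm sp}-\ell_j)^+ .
\]
Now (ii) follows from (i).
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}\label{secB}

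For the divergence operator, \cite[Theorem 1.3]{ADHR} states the following: if
$\dv S=0$ and $B$ is a Borel set of zero $h$-dimensional integral-geometric
measure, then the polar of $S$ has rank less than $h$ at $|S|$-a.e.\ point of
$B$. As in \cite{ADHR}, this yields a rectifiability criterion.

\begin{Lemma}\label{lemrect}
Let $\Sigma$ be a Borel set on which $\rank\wt S\ge h$ and the upper
$h$-dimensional density of $e$ is positive. Then $e\res\Sigma$ is
$h$-rectifiable. At $e$-a.e.\ $x\in\Sigma$, the measures $r^{-h}Z(x+r\,\cdot\,)$
converge as $r\to0$ to a positive multiple of $\wt Z(x)\HH^h\res T_x$, where
$T_x$ is the tangent space. Moreover $\wt S(x)\nu=0$ for every covector $\nu$
normal to $T_x$.
\end{Lemma}

\begin{proof}
The measures $e$ and $|S|$ are comparable, so $e\res\Sigma$ vanishes on sets of
zero integral-geometric measure. These include the $\HH^h$-null sets and, by
the Besicovitch--Federer theorem, the purely unrectifiable sets of finite
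$\HH^h$ measure. The density assumption makes $\Sigma$ $\sigma$-finite for
$\HH^h$. Hence $e\res\Sigma$ is rectifiable. The blow-up follows by
differentiation of measures, and the last assertion expresses that the blow-up
is divergence free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
\emph{Case (i): $k=1$.} The function $u_\eps(x+r\,\cdot\,)$ solves \eqref{eq}
with $\eps/r$ in place of $\eps$, and the corresponding limit measure is
$r^{-n}Z(x+r\,\cdot\,)$.

\emph{Step 1: density and rank.} We claim that there is
$\delta=\delta(n,W)\in(0,\frac14)$ such that, at $e$-a.e.\ point where
$\wt M_{00}<2\delta$, the upper $n$-density of $e$ is positive and
$\rank\wt S\ge n$.

Almost every point $x$ is a Lebesgue point of $\wt Z$. Almost every point also
satisfies $\liminf_{r\to0}e(B_{2r}(x))/e(B_r(x))\le2^N$, because otherwise
$e(B_r(x))=o(r^N)$. If the claim fails, then for each $j$ there are a limit
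measure and such a point $x_j$, with $\wt M_{00}(x_j)<1/j$, at which one of the
two conclusions fails. We rescale around $x_j$ at a suitable small radius, and
then take $\eps$ small. This produces solutions $u_j$ as in Proposition
\ref{propclear}, with
\[
\int_{B_1}e_j\ge2^{-N-1}a_j,\qquad
\frac{\int_{B_1}Z_j}{\int_{B_1}e_j}-\wt Z(x_j)\to0,
\]
and with $a_j<1/j$ whenever the density at $x_j$ vanishes. By Proposition
\ref{propclear}(ii), the latter happens only for finitely many $j$. By part (i),
$\tr\wt M_{\rm sp}(x_j)\le\wt\ell(x_j)+o(1)$, while $\wt\ell(x_j)\to1$. So, for
large $j$, at most one eigenvalue of $\wt M_{\rm sp}(x_j)$ exceeds $2/3$. By
\eqref{alg}, $\wt S(x_j)$ is then positive definite on a subspace of dimension
$n$, and has rank at least $n$. This contradiction proves the claim.

\emph{Step 2: rectifiability.} We apply Step 1 and Lemma \ref{lemrect} in a
countable dense set of frames, and find that $e\res\Gamma_\delta$ is
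$n$-rectifiable. In a frame where $\wt M_{00}<2\delta$, the first row of
$\wt S\nu=0$ reads $\nu_0=\sum_{i\ge1}\wt M_{0i}\nu_i$. Since
$\sum_i\wt M_{0i}^2\le\wt M_{00}\tr\wt M<4\delta<1$, the normal $\nu$ is
space-like.

\emph{Step 3: equipartition.} Let $x\in\Gamma_0$ be a point at which Lemma
\ref{lemrect} applies, and work in a frame where $\wt M_{00}(x)=0$. Then
$\wt M_{0i}=0$, $\wt\ell=1$ and $\nu_0=0$, so we may assume that $\nu=\ee_n$. A
diagonal argument gives solutions $u_j$, with $\eps_j\to0$ and domains
exhausting $\R^N$, such that
\[
Z_j\,dx\rightharpoonup\theta_0\,\wt Z(x)\,\HH^n\res\{x^n=0\},\qquad
0<\theta_0<\infty .
\]
The identity $\wt S\ee_n=0$ gives $\wt M\ee_n=\ee_n$, and Proposition
\ref{propclear}(i) gives $\tr\wt M\le1$. Hence $\wt M=\ee_n\otimes\ee_n$ and
$\wt w=\frac12$. This proves that $S=P\ell$ and $\ell=2w$ on $\Gamma_0$. On
$\{x^n=0\}$ the Minkowski area equals $\HH^n$, so $d\ell/d\mu=\theta_0$ at $x$.

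\emph{Step 4: integrality.} We must show that $\theta_0\in\sigma\mathbb Z$.
Write points as $(y,z)$ with $z=x^n$. Take $0\le\phi\in C_c^\infty(-1,1)$, equal
to $1$ on $[-\frac12,\frac12]$, and set
\[
\rho_j(y)=\int\phi(z)e_j\,dz,\qquad
\tau_j(y)=\int_{|z|<1}\eps_j|D_yu_j|^2dz+\int_{1/4<|z|<1}e_j\,dz .
\]
By Step 3, $\rho_j\rightharpoonup\theta_0$ as measures and $\tau_j\to0$ in
$L^1_\loc$. Integrating in $z$ the first $n$ rows of $\dv S_j=0$ against $\phi$,
we get $D\rho_j=\dv A_j+b_j$ with $|A_j|+|b_j|\le C\tau_j$. By Allard's strong
constancy lemma (\cite{Al}, see \cite[Lemma 2.1]{ADHR}), nonnegative functions
which are bounded in $L^1_\loc$ and satisfy such an identity, with
$A_j,b_j\to0$ in $L^1_\loc$, are precompact in $L^1_\loc$. Thus
$\rho_j\to\theta_0$ in $L^1_\loc$. By Fubini's theorem, after passing to a
subsequence, there is $y_0$ such that
\begin{equation}\label{line}
\rho_j(y_0+\eps_j\,\cdot\,)\to\theta_0,\qquad
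\tau_j(y_0+\eps_j\,\cdot\,)\to0\qquad\text{in }L^1_\loc(\R^n).
\end{equation}

For $z$ in the interval $I_j=\{|z|<1/(2\eps_j)\}$, let
$v_j^z=u_j((y_0,\eps_jz)+\eps_j\,\cdot\,)$ and $E_j(z)=E(v_j^z)$. Fix $\Lambda$,
and let $J_j=\{z\in I_j:E_j(z)\ge c_\Lambda\}$. By \eqref{good}, inequality
\eqref{bad} with $R=R_\Lambda$ holds for $v_j^z$ when $z\in I_j\setminus J_j$.
Integrating in $z$ and using \eqref{line}, we find
\begin{equation}\label{count}
\int_{I_j}E_j\,dz\to\theta_0|B_1|,\qquad
\limsup_j\int_{I_j\setminus J_j}E_j\,dz\le C\theta_0/\Lambda .
\end{equation}
Again by \eqref{line}, the $2$-separated subsets of $J_j$ have bounded
cardinality, and $|z|\le1+1/(4\eps_j)$ on $J_j$ for large $j$. Along a
subsequence we can thus choose $z_j^1,\dots,z_j^r\in J_j$, with $r\ge0$ fixed,
whose mutual distances diverge, and such that $J_j$ stays within a bounded
distance of them.

By \eqref{line}, the solutions $v_j^z$ with $z=z_j^i$ are $(\Lambda',R_j)$-good
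for some $\Lambda'$ and some slowly diverging $R_j$. Let $U$ be a limit given
by Lemma \ref{lemmicro}. By \eqref{line}, $U$ depends only on $x^n$ and has
finite energy per unit area. Since $E(U)>0$, it is a translate of $\pm q$, and
this energy is $\sigma$. By the strong convergence,
\[
\lim_{L\to\infty}\lim_{j\to\infty}\int_{|z-z_j^i|<L}E_j\,dz=\sigma|B_1| .
\]
With \eqref{count} this gives $0\le\theta_0-r\sigma\le C\theta_0/\Lambda$. As
$\Lambda$ is arbitrary, $\theta_0\in\sigma\mathbb Z$.

If (A3) holds, these conclusions are valid $e$-a.e. They imply (A1), (A2) and
(A4), and stationarity is the identity $\dv S=0$. Conversely, if $S=P\ell$ then
$e=P_{00}\ell$ and $M=(\nu\otimes\nu)\ell$ with $\nu$ space-like, which gives
(A3).

\emph{Case (ii): $k=2$.} Let $x\in\Gamma_0$, and take a frame where
$\wt M_{00}(x)=0$. Then $\wt S=\diag(1,\Id-\wt M_{\rm sp})$ and
$\tr\wt M_{\rm sp}=2-2\wt w\le2$. So $1$ is an eigenvalue of $\wt M_{\rm sp}$ of
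multiplicity at most two, and $\rank\wt S\ge n-1$. Lemma \ref{lemrect} with
$h=n-1$ shows that $e\res\Sigma$ is rectifiable, and that the eigenspace is the
normal space. The trace identity then forces $\wt w=0$ and $\wt S=P$.
\end{proof}

We close by comparing the theorems with the solutions of Section
\ref{secspecial}. In \cite{BNO1}, the small ripples of Neu \cite{Neu} are taken
as an indication that (A4) may be indispensable. By Theorem \ref{thmB} it is
not. The limit \eqref{ripple} of rippled walls satisfies (A1), (A2) and (A4),
and yet $S\ne P\ell$. The assumption which fails there is (A3).

The first solution of Section \ref{secdiffuse} shows that the varifold in
Theorem \ref{thmA} need not be rectifiable. The second shows that (A3) does not
imply (A2) when $k=2$, and that the linear wave cannot be omitted from Theorem
\ref{thmA}(i). Indeed, $\tr Q\le n-1$ on $\GG_2$, with equality only for
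euclidean orthogonal projections. The tensor \eqref{phase} has
$\tr S=(n-1)S_{00}$ but is not positive semidefinite, so it is not of the form
$S_V$.

Two questions remain open. For $k=1$ and $n\ge3$, we do not know whether the
component $V_2$ can always be omitted. This would follow from $\ell\le2w$,
which is an averaged lorentzian form of Modica's inequality. For $k=2$, we do
not know whether (A3) alone makes the varifold $V$ of Theorem \ref{thmA}(i)
rectifiable.

\end{document}
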